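# Existence and Non-Existence of Steady States for Anharmonic Chains Coupled to Two Heat Baths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a chain of anharmonic oscillators of arbitrary length whose ends are coupled to two heat baths at *arbitrary* temperatures, and we ask how strongly it must be confined to have a steady state. Under a condition on the couplings, we prove that there is a unique, exponentially attracting invariant measure as soon as the *force* diverges at infinity, however slowly. Neither quadratic growth nor homogeneity is needed, and the springs may be softer than harmonic. For bounded pinning forces, we prove existence and uniqueness down to logarithmic potentials and determine the threshold. Finally, we show that the condition on the force cannot be replaced by quadratic growth of the energy. For any two different temperatures, we construct a chain with harmonic springs which has *no* steady state, although its potential lies between two positive quadratic forms and all its derivatives of order two or more are bounded.

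## 1. Introduction

In this paper, we ask which potentials allow a finite chain of anharmonic oscillators, driven at its ends by two heat baths, to settle in a *steady state*. At equal temperatures the answer is read off from the Gibbs weight: the energy must grow fast enough for this weight to be integrable. We show that at different temperatures the growth of the energy does not decide the question. Quadratic growth can be insufficient, while logarithmic growth can be sufficient.

We first recall what is known. The model is that of Eckmann, Pillet and Rey-Bellet [EPR1]. They proved the existence of a steady state when the potential is a positive quadratic form plus a function with bounded derivatives, and uniqueness and mixing when the temperatures are close. The last restriction was removed in [EPR2], and faster growing potentials were treated in [EH]. Exponential convergence was proved in [RT2], and then for Langevin baths in [Ca] and for networks in [CEHR]. In [RT2] and [CEHR], the pinning and the springs are asymptotically homogeneous, of degrees $a$ and $b$ with
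$$2\le a\le b .$$
Perturbations of harmonic systems are studied further in [Ra], [Me] and [Lu]. The case $a>b$ raises the different problem of breathers [HM1], which we do not address. A recent review is [GLM].

Much less is known below degree two. The closest work is that of Hairer [Ha2], who treats two oscillators joined by a harmonic spring, with one bath at infinite temperature. He covers all $a>0$ and indicates that a threshold appears for logarithmic pinning. (His introduction quotes the earlier results on chains as valid down to linear growth, but the theorems of [RT2] and [CEHR] assume $a\ge2$.) In the other direction, it is noted in [RT2] that the proof given there breaks down if the potential has local minima accumulating at infinity. We know of no earlier example of a quadratically confined chain, with both temperatures finite, for which the conclusion itself fails.

We prove three theorems, for chains of any length. The first replaces the growth assumptions by the divergence of $|\nabla V|$. It covers the potentials of [EPR1], [RT2] and, for chains, [CEHR], and extends the range of exponents to $1<a\le b$. The second treats bounded pinning forces. It covers $0<a\le1<b$ and locates the threshold for logarithmic pinning. The third is the counterexample.

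For the existence results we follow [RT2] and [CEHR] in using an exponential of the energy and a scaling argument. There are two new difficulties. A large energy no longer implies a strong force, and for soft springs the natural time scale diverges with the energy. We therefore rescale by the size of the *force*, over a time which depends on the state. We also do not compare the random trajectory with a deterministic one, since the limiting equations need not have unique solutions.

The counterexample is a version of Landauer's blowtorch effect [La], produced here by the potential alone. The chain climbs a soft slope with the help of both baths, but in a stiff well its last particle feels only the cold one. A sequence of such wells acts as the traps of Bouchaud's model [Bo].

We keep the baths of [EPR1] and the chain geometry throughout.

## 2. Description of the Model and Statement of the Results

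The chain consists of $n\ge2$ particles with positions $q_j\in\mathbf R^d$ and momenta $p_j\in\mathbf R^d$. The baths L and R are wave fields at temperatures $T_{\rm L},T_{\rm R}>0$, coupled to $q_1$ and $q_n$. For the couplings of [EPR1, Section 2], they can be replaced by finitely many variables $r_\alpha\in\mathbf R^d$, where $\alpha=(i,m)$, $i\in\{{\rm L},{\rm R}\}$ and $m=1,\dots,M$. Each comes with constants $\lambda_\alpha,\gamma_\alpha>0$. We set $T_\alpha=T_i$, and $j_\alpha=1$ or $n$ according to the side.

We use the variables $s_\alpha=r_\alpha/\lambda_\alpha-\lambda_\alpha q_{j_\alpha}$ and the effective potential $V$, which is the potential of the chain minus $\frac12\sum_\alpha\lambda_\alpha^2|q_{j_\alpha}|^2$. Then Eq. (2.9) of [EPR1] becomes
$$
\begin{aligned}
\mathrm dq&=p\,\mathrm dt,\\
\mathrm dp&=(-\nabla V(q)+\Lambda s)\,\mathrm dt,\\
\mathrm ds&=(-\Gamma s-\Lambda^{\rm T}p)\,\mathrm dt+\Sigma\,\mathrm dw .
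\end{aligned}\tag{2.1}
$$
Here $(\Lambda s)_j=\sum_{\alpha:\,j_\alpha=j}\lambda_\alpha s_\alpha$, $\Gamma={\rm diag}(\gamma_\alpha)$, $\Sigma={\rm diag}(\sqrt{2\gamma_\alpha T_\alpha})$, and $w$ is a standard Wiener process. We always assume that
$$V(q)=\sum_{j=1}^nU_j(q_j)+\sum_{j=1}^{n-1}U_j^{(2)}(q_j,q_{j+1})$$
is smooth and bounded below, and we add a constant so that $V\ge0$.

We write $x=(q,p,s)\in X$, and denote by $P^t$ the transition semi-group and by $L$ its generator. The energy is
$$G(x)=\tfrac12|p|^2+V(q)+\tfrac12|s|^2 .$$
We set $\beta_i=1/T_i$ and $\beta_{\min}=\min(\beta_{\rm L},\beta_{\rm R})$. For $z\in\mathbf R^d$, we let $[z]_j\in\mathbf R^{dn}$ have $z$ in the $j$-th place and zeros elsewhere. Our hypotheses are the following.

**H1)** Confinement: $|\nabla V(q)|\to\infty$ as $|q|\to\infty$.

**H2)** Coupling at large scales: There is a $b>1$ with the following property. Whenever $\ell_k\to\infty$ and $|\nabla V(q^k)|\le\ell_k^{b-1}$, the maps
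$$F^k(y)=\ell_k^{1-b}\,\nabla V(q^k+\ell_ky)\tag{2.2}$$
have a subsequence which converges uniformly on $\{|y|\le1\}$. For every such limit $F=(F_1,\dots,F_n)$ and every $j<n$, the point $z=0$ is an isolated solution of $F_j([z]_{j+1})=F_j(0)$.

**H3)** Non-degeneracy: For $j<n$, the vectors $\partial_{q_j}^\nu\nabla_{q_{j+1}}U_j^{(2)}$, $|\nu|\ge1$, span $\mathbf R^d$ at every point.

**Remark.** Condition H2 says that at large scales each particle still feels a displacement of its right neighbor. It does not prescribe an asymptotic shape for $V$. Condition H3 is the one used in [RT2].

**Example 1.** Suppose that $\nabla^2V$ is bounded and that each matrix $\nabla_{q_j}\nabla_{q_{j+1}}U_j^{(2)}$ is uniformly positive or uniformly negative definite. Then H2 holds with $b=2$, and so does H3. The hypotheses of [EPR1], with its restriction on the $\lambda_\alpha$, give in addition $|\nabla V|\ge c|q|-C$. But H1 asks for much less. For instance, it holds for harmonic springs and any convex pinning of superlinear growth.

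**Example 2.** We say that *the springs have degree $b>1$* if $U_j^{(2)}=W_j(q_{j+1}-q_j)$ and
$$\nabla W_j(z)=\nabla W_j^\infty(z)+o(|z|^{b-1})\qquad(|z|\to\infty),$$
where $W_j^\infty$ is $\mathcal C^1$, homogeneous of degree $b$ and positive for $z\ne0$, with a locally injective gradient. Suppose also that $\nabla U_j(z)=\nabla U_j^\infty(z)+o(|z|^{a-1})$, with $U_j^\infty$ of class $\mathcal C^1$, homogeneous of degree $a$ and positive for $z\neq0$. If $1<a\le b$, then H1 and H2 hold. The case $a\ge2$ contains Conditions C3–C5 of [CEHR].

Both examples are verified in Appendix A. Our main results are the following.

**Theorem 2.1.** *Assume H1–H3. For all $T_{\rm L},T_{\rm R}>0$, the process (2.1) has a unique invariant probability measure $\mu$, and $\mu$ has a $\mathcal C^\infty$ density. If $0<\theta<\theta'<\beta_{\min}$, then $\mu(e^{\theta G})<\infty$, and there are $C,c>0$ such that*
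$$|P^tf(x)-\mu(f)|\le Ce^{-ct}e^{\theta'G(x)}\tag{2.3}$$
*for all $t\ge0$, $x\in X$ and $|f|\le e^{\theta G}$. If $b\ge2$, one can take $\theta'=\theta$.*

When the pinning forces are bounded, H1 fails. The relevant temperature is then an average, weighted by the frictions:
$$\eta_\alpha=\lambda_\alpha^2/\gamma_\alpha,\qquad\eta=\sum_\alpha\eta_\alpha,\qquad T_*=\eta^{-1}\sum_\alpha\eta_\alpha T_\alpha .$$

**Theorem 2.2.** *Assume that the springs have degree $b>1$, that H3 holds, and that all $\nabla U_j$ are bounded. Assume that for each $j$, as $|z|\to\infty$, either $z\cdot\nabla U_j(z)\to\infty$, in which case we set $\kappa_j=\infty$, or*
$$\nabla U_j(z)=\kappa_j\,z/|z|^2+o(1/|z|),\qquad0\le\kappa_j<\infty .$$
*Let $\kappa=\sum_j\kappa_j$.*

1. *If $\kappa>d\,T_*$, there is a unique invariant probability measure $\mu$. It has a $\mathcal C^\infty$ density, and $P^t(x,\cdot)\to\mu$ in total variation for every $x$.*
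2. *If $\kappa<d\,T_*$, there is no invariant probability measure.*

**Remark.** For $U_j(z)=\frac12\kappa_j\log(1+|z|^2)$, the Gibbs state at temperature $T$ exists if and only if $\kappa>d\,T$. A steady state can therefore exist although the chain cannot be in equilibrium with the hotter bath. We do not decide the case $\kappa=d\,T_*$, and we claim no rate of convergence in Theorem 2.2.

In particular, let $U_j(z)=(1+|z|^2)^{a/2}$ and $W_j(z)=(1+|z|^2)^{b/2}$, with $b>1$. Then there is a unique attracting steady state for all $0<a\le b$, and the convergence is exponential if $a>1$.

**Theorem 2.3.** *Let $d=1$, $n\ge2$ and $T_{\rm L}>T_{\rm R}$, and let the $\lambda_\alpha,\gamma_\alpha$ be arbitrary. Let $V_0(q)=\frac12q\cdot\mathbf Qq$, where $\mathbf Q$ is positive definite and tridiagonal, with $\mathbf Q_{j,j+1}\ne0$ for all $j<n$. There are a smooth function $u$, all of whose derivatives of order at least two are bounded, and a constant $c>0$, such that $V(q)=V_0(q)+u(q_n)$ satisfies*
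$$cV_0\le V\le V_0$$
*and the process (2.1) has no invariant probability measure.*

**Remark.** This potential satisfies H2 and H3, and it has a Gibbs state with Gaussian tails at every temperature. It departs from the assumptions of [EPR1] only in that $u'(z)=O(|z|)$ is not bounded. This growth is the borderline: if $u''$ is bounded and $u'(z)=o(|z|)$, then Theorem 2.1 applies.

The existence proofs rest on one fact. If the forces or the velocities are large anywhere in the chain, then $s$ cannot stay bounded in mean square. Since $|s|^2$ measures the dissipation, this yields a Liapunov function. For Theorem 2.2 we apply the same estimate to the internal energy of the chain, and we treat the translations with a collective coordinate.

In Section 3 we prove Theorems 2.1 and 2.2, assuming the main estimate, Proposition 3.3. That estimate is proved in Section 4. Section 5 contains the proof of Theorem 2.3, and three appendices contain auxiliary results. The letters $c$ and $C$ denote positive constants which may change from line to line.

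## 3. Invariant Measure: Existence and Ergodic Properties

### 3.1. Basic properties of the dynamics

For a continuous path $w$ with $w(0)=0$, Eq. (2.1) is an ordinary differential equation for $(q,p,\tilde s)$, where $\tilde s=s-\Sigma w$. Along its solutions,
$$\frac{\mathrm d}{\mathrm dt}G(q,p,\tilde s)\le C|w|\,\bigl(1+G(q,p,\tilde s)\bigr).$$
Hence the solution exists for all times and depends continuously on $x(0)$ and $w$.

**Lemma 3.1.** *Under H3, the measures $P^t(x,\cdot)$ have a density which is smooth on $(0,\infty)\times X\times X$, and every invariant measure has a smooth density. The map $(t,x)\mapsto P^t(x,\cdot)$ is continuous in total variation for $t>0$.*

**Proof.** Let $X_0$ be the drift of (2.1). The noise gives the fields $\nabla_s$, and their brackets with $X_0$ give $\nabla_{p_1}$. Suppose we have obtained $\nabla_{p_1},\dots,\nabla_{p_j}$. Modulo $\nabla_s$, we have $[\nabla_{p_j},X_0]=\nabla_{q_j}$. Modulo the fields already obtained, the iterated brackets of $X_0$ with $\nabla_{q_j}$ are $\pm\,\partial_{q_j}^\nu\nabla_{q_{j+1}}U_j^{(2)}\cdot\nabla_{p_{j+1}}$. By H3 these give $\nabla_{p_{j+1}}$.

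Thus Hörmander's condition holds, and the smoothness follows from his theorem [Hö], as in [EPR1, Section 3.1]. The last assertion follows from Scheffé's lemma. ∎

**Lemma 3.2.** *Assume H3, and that $e^{-\beta V}$ is integrable for some $\beta>0$.*

1. *For every $x$ and every non-empty open set $O$, there is a $t>0$ with $P^t(x,O)>0$.*
2. *There is a ball $B$ with the following property. For every compact set $\mathcal K$ and every sufficiently large $t$, there is a $\delta>0$ such that $P^t(x,\mathrm dy)\ge\delta\,1_B(y)\,\mathrm dy$ for all $x\in\mathcal K$.*

The proof is given in Appendix B.

### 3.2. Proof of Theorem 2.1

With $b$ as in H2, we attach to each state a length and two times:
$$\ell(x)=\max\bigl(1,\ |\nabla V(q)|^{1/(b-1)},\ |p|^{2/b},\ |s|\bigr),\qquad\tau_0(x)=\ell(x)^{1-b/2},\qquad\tau(x)=\lceil\tau_0(x)\rceil .$$
Note that $\tau\le2\ell^{1/2}$, and that $\tau=1$ if $b\ge2$. We call a smooth function $\mathcal E$ on $X$ *admissible* if it has the following two properties.

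**E1)** $\mathcal E$ is bounded on every set $\{\ell\le\ell_0\}$, and $\mathcal E/\tau\to\infty$ as $\ell\to\infty$.

**E2)** For every $\theta\in(0,\beta_{\min})$ there are $C,c>0$ with $Le^{\theta\mathcal E}\le(C-c|s|^2)\,e^{\theta\mathcal E}$.

Our main estimate, proved in Section 4, does not use H1.

**Proposition 3.3.** *Assume H2, and let $\mathcal E$ be admissible. Let $0<\theta<\theta'<\beta_{\min}$, where $\theta'=\theta$ is allowed if $b\ge2$. Then there is a measurable function $\mathcal W$ with*
$$e^{\theta\mathcal E}\le\mathcal W\le Ce^{\theta'\mathcal E},\qquad P^1\mathcal W\le e^{-1/2}\,\mathcal W+C .$$

By E2 we have $P^te^{\theta\mathcal E}\le e^{Ct}e^{\theta\mathcal E}$. The proposition therefore implies
$$P^te^{\theta\mathcal E}\le Ce^{-t/2}e^{\theta'\mathcal E}+C\qquad(t\ge0).\tag{3.1}$$

**Lemma 3.4.** *Under H1 and H2, the energy $G$ is admissible, and $V(q)\ge|q|-C$.*

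**Proof.** Property E2 follows from
$$Le^{\theta G}=\theta\sum_\alpha\gamma_\alpha\bigl(d\,T_\alpha-(1-\theta T_\alpha)|s_\alpha|^2\bigr)e^{\theta G}.$$
By H1, the sets $\{\ell\le\ell_0\}$ are compact. For E1 it remains to show that $G\ge c\,\ell^{\min(b,2)}$ for large $\ell$.

Suppose that $G/\ell^{\min(b,2)}\to0$ along a sequence $x^k$ with $\ell_k=\ell(x^k)\to\infty$. For large $k$, $\ell_k$ can equal neither $|p^k|^{2/b}$ nor $|s^k|$, so that $|\nabla V(q^k)|=\ell_k^{b-1}$. By H2 we may assume that $F^k\to F$, with $|F(0)|=1$. Since $V\ge0$, we get, for a small fixed $\varepsilon$ and large $k$,
$$V(q^k)\ge V(q^k)-V\bigl(q^k-\varepsilon\ell_kF(0)\bigr)=\ell_k^b\int_0^\varepsilon F^k\bigl(-tF(0)\bigr)\cdot F(0)\,\mathrm dt\ge\tfrac12\varepsilon\,\ell_k^b .$$
This is a contradiction.

Finally, choose $R$ with $|\nabla V|\ge1$ for $|q|\ge R$. Follow the flow of $-\nabla V/|\nabla V|$ from $q$ for a time $|q|-R$. It lowers $V$ at a rate at least 1, so $V(q)\ge|q|-R$. ∎

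**Proof of Theorem 2.1.** We use Harris' theorem in the form of [HM2, Theorem 1.2]. Suppose that a Markov kernel $P$ satisfies $P\mathcal W\le\gamma\mathcal W+K$ with $\gamma<1$. Suppose also that the $P(x,\cdot)$ dominate a common non-zero measure on $\{\mathcal W\le R\}$, for some $R>2K/(1-\gamma)$. Then $P$ has a unique invariant probability measure, this measure integrates $\mathcal W$, and $P^k$ converges to it exponentially in the supremum norm with weight $1+\mathcal W$.

Take $\mathcal W$ from Proposition 3.3, with $\mathcal E=G$. For all integers $N\ge1$ we have $P^N\mathcal W\le e^{-1/2}\mathcal W+K$, with $K$ independent of $N$. The sets $\{\mathcal W\le R\}$ are bounded, and Lemma 3.2 applies by Lemma 3.4. So Harris' theorem applies to $P^N$ for large $N$.

The resulting measure $\mu$ is invariant under every $P^t$, since $\mu P^t$ is invariant under $P^N$. For $|f|\le e^{\theta G}$ and $0\le t<N$ we have $|P^tf|\le C\mathcal W$. Writing a general time as $kN+t$ gives (2.3). The density is smooth by Lemma 3.1. ∎

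### 3.3. Proof of Theorem 2.2

Under the assumptions of the theorem, H2 holds (Appendix A). We introduce the internal size of the chain and a collective coordinate:
$$\rho=1+|p|+|s|+\sum_{j<n}|q_{j+1}-q_j|,\qquad Y=\frac1\eta\Bigl(\sum_jp_j+\sum_\alpha\bigl(\lambda_\alpha\gamma_\alpha^{-1}s_\alpha+\eta_\alpha q_{j_\alpha}\bigr)\Bigr).$$
The coordinate $Y$ plays the role of the center of mass in [Ha2]. We have $|q_j-Y|\le C\rho$ for all $j$.

The forces of the springs cancel in $\mathrm dY$, and so do the terms in $s$ and $p$. With $\Phi=\sum_j\nabla U_j(q_j)$, we find the exact equation
$$\mathrm dY=-\eta^{-1}\Phi\,\mathrm dt+\sqrt{2T_*/\eta}\;\mathrm d\tilde w,$$
where $\tilde w$ is a standard Wiener process in $\mathbf R^d$. Thus, for a function $g$ of $Y$,
$$\eta\,Lg=T_*\Delta g-\Phi\cdot\nabla g .\tag{3.2}$$

**Lemma 3.5.** *For every $x$ we have $\sup_tP^t\rho^2(x)<\infty$. Every invariant probability measure $\mu$ satisfies $\mu(e^{A\rho})<\infty$ for all $A$.*

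**Proof.** Let $\widehat U$ be the convolution of $z\mapsto\sum_jU_j(z)$ with a smooth probability density of compact support. Then $\widehat U-\sum_jU_j$, $\nabla\widehat U$ and $\nabla^2\widehat U$ are bounded. We claim that $\mathcal E=G-\widehat U(Y)$ is admissible.

First, $\mathcal E$ differs from $\frac12|p|^2+\frac12|s|^2+\sum_jW_j$ by at most $C\rho$. Hence it is bounded when $\rho$ is, and
$$\mathcal E\ge c\,\rho^{\min(b,2)}-C.\tag{3.3}$$
By (A.1), $\rho$ is bounded when $\ell$ is. Moreover $\ell\le C\rho^2$, so that $\tau\le C\rho$. This proves E1.

Next, by (3.2), $L\mathcal E=-\sum_\alpha\gamma_\alpha|s_\alpha|^2+O(1)$, and $\nabla_{s_\alpha}\mathcal E=s_\alpha+O(1)$. Property E2 then follows from
$$Le^{\theta\mathcal E}=\theta\Bigl(L\mathcal E+\theta\sum_\alpha\gamma_\alpha T_\alpha|\nabla_{s_\alpha}\mathcal E|^2\Bigr)e^{\theta\mathcal E}.$$

The first assertion is now a consequence of (3.1) and (3.3). If $\mu$ is invariant, then
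$$\mu\bigl(\min(e^{\theta\mathcal E},N)\bigr)\le\mu\bigl(\min(P^te^{\theta\mathcal E},N)\bigr).$$
Letting $t\to\infty$ and then $N\to\infty$ gives $\mu(e^{\theta\mathcal E})<\infty$. Since $\min(b,2)>1$, the second assertion follows from (3.3). ∎

**Existence.** Let $\kappa>d\,T_*$, fix $x$, and set $\mu_t=t^{-1}\int_0^tP^{t'}(x,\cdot)\,\mathrm dt'$. Suppose that there is no invariant probability measure.

By the Feller property, a vague limit point $\bar\mu$ of $\mu_t$ satisfies $\bar\mu P^{t}\le\bar\mu$. The total masses are equal, so $\bar\mu$ is invariant and must vanish. Together with Lemma 3.5, this shows that $\mu_t(|q_j|\le R)\to0$ for all $j$ and $R$. Now
$$Y\cdot\nabla U_j(q_j)\ge q_j\cdot\nabla U_j(q_j)-C\rho\,|\nabla U_j(q_j)| .$$
The first term is bounded below and tends to $\kappa_j$ as $|q_j|\to\infty$. The $\mu_t$-average of the second term is bounded. If $\kappa_j<\infty$, this average tends to zero by the Schwarz inequality, because $\nabla U_j$ vanishes at infinity. Therefore $\liminf\mu_t(Y\cdot\Phi)\ge\kappa$.

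On the other hand, (3.2) gives
$$0\le\frac\eta{2t}\,\mathbf E_x|Y(t)|^2=\frac\eta{2t}|Y(0)|^2+d\,T_*-\mu_t(Y\cdot\Phi).$$
This contradicts $\kappa>d\,T_*$. So there is an invariant probability measure $\mu$, and its density is smooth by Lemma 3.1.

**Convergence and uniqueness.** Since $\kappa>0$, we have
$$V\ge c\log(1+|q_1|)+c\sum_j|q_{j+1}-q_j|^b-C .$$
Hence Lemma 3.2 applies. It shows that $\mu$ charges every non-empty open set. It also shows that for any $x,x'$, the measures $P^N(x,\cdot)$ and $P^N(x',\cdot)$ are not mutually singular for large $N$. By [KS, Theorem 2], this property and the existence of $\mu$ imply that
$$\phi(x)\equiv\lim_{t\to\infty}\|P^t(x,\cdot)-\mu\|_{\rm TV}$$
vanishes $\mu$-almost everywhere. (The limit exists by monotonicity.) But $|\phi(x)-\phi(x')|\le\|P^1(x,\cdot)-P^1(x',\cdot)\|_{\rm TV}$, so $\phi$ is continuous. Therefore $\phi\equiv0$, which also proves uniqueness.

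**Non-existence.** Let $\kappa<d\,T_*$, and suppose that $\mu$ is an invariant probability measure. All $\kappa_j$ are finite, so $|Y|\,|\Phi|\le C\rho$. Moreover, there are $\varepsilon,\delta,R_0>0$ such that
$$Y\cdot\Phi\le d\,T_*-\delta\qquad\text{when }|Y|\ge R_0\text{ and }\rho\le\varepsilon|Y| .$$

By Itô's formula, $\mu(Lg)=0$ if $g$ is a smooth function of $Y$ with compact support. Let $\psi$ be smooth and convex, with $\psi=0$ on $[0,1]$ and $\psi'=1$ on $[4,\infty)$. For $R\ge R_0$, put $g=R^2\psi(|Y|^2/R^2)$. If $\chi$ is a smooth cutoff equal to 1 near the origin, then $|L(g\,\chi(Y/N))|\le C\rho$ uniformly in $N\geq1$. So $\mu(Lg)=0$ by dominated convergence.

By (3.2) and convexity, $\eta Lg\ge2\psi'(|Y|^2/R^2)\,(d\,T_*-Y\cdot\Phi)$. Separating the cases $\rho\le\varepsilon R$ and $\rho>\varepsilon R$, we obtain
$$\mu(|Y|\ge2R)\le C\,\mu\bigl(\rho\,1_{\{\rho>\varepsilon R\}}\bigr),$$
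with $C$ independent of $R$. By Lemma 3.5, the right side decays faster than any exponential in $R$. So $\mu(e^{A|Y|})<\infty$ for all $A$.

The cutoff argument now applies to $g=e^{AY^{(1)}}$, where $Y^{(1)}$ is the first component of $Y$. It gives
$$0=\eta\,\mu(Lg)\ge\bigl(T_*A^2-A\|\Phi\|_\infty\bigr)\,\mu(g),$$
which is false for large $A$. This completes the proof of Theorem 2.2. ∎

## 4. Dissipation Estimates and Proof of Proposition 3.3

We assume H2 throughout this section. The first two lemmas are deterministic: $w$ is any continuous path with $w(0)=0$.

**Lemma 4.1.** *For every $K>0$ there is an $\ell_0$ with the following property. Let $\ell(x(0))\ge\ell_0$ and $\tau_0=\tau_0(x(0))$. If $|w|\le K(1+\tau_0)$ on $[0,\tau_0]$, then*
$$\int_0^{\tau_0}|s(t)|^2\,\mathrm dt\ge K\tau_0 .$$

**Proof.** Suppose not. Then the conclusion fails for a sequence of solutions $x^k(t)$ with $\ell_k=\ell(x^k(0))\to\infty$. Let $\tau_k=\ell_k^{1-b/2}$, and for $0\le t\le1$ set
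$$y^k(t)=\frac{q^k(\tau_kt)-q^k(0)}{\ell_k},\qquad\sigma^k(t)=s^k(\tau_kt).$$
By assumption, $\int_0^1|\sigma^k|^2\,\mathrm dt\le K$. Define $F^k$ by (2.2), centered at $q^k(0)$. The first two equations of (2.1) become
$$\ddot y^k=-F^k(y^k)+\ell_k^{1-b}\Lambda\sigma^k,\qquad y^k(0)=0,\qquad\dot y^k(0)=\ell_k^{-b/2}p^k(0).$$
Since $b>1$, the term in $\sigma^k$ tends to zero in ${\rm L}^1(0,1)$.

We pass to a subsequence along which $F^k\to F$ uniformly on the unit ball, $\dot y^k(0)$ converges, and $s^k(0)/\ell_k\to\hat s$. Since the $F^k$ are uniformly bounded, there is a $t_0\in(0,1]$ such that, for large $k$, $|y^k|\le1$ and $|\dot y^k|\le2$ on $[0,t_0]$. By the Arzelà–Ascoli theorem, a further subsequence converges uniformly on $[0,t_0]$ to a solution of
$$\ddot y=-F(y),\qquad y(0)=0,\qquad\dot y(0)=\lim\dot y^k(0).$$
The definition of $\ell$ gives
$$\max\bigl(|F(0)|,\ |\dot y(0)|,\ |\hat s|\bigr)=1 .\tag{4.1}$$

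We next integrate the third equation of (2.1) and divide by $\ell_k$. The friction term and the noise are both $O(1+\tau_k)$, so
$$\Lambda^{\rm T}y^k(t)=\frac{s^k(0)}{\ell_k}-\frac{\sigma^k(t)}{\ell_k}+O\Bigl(\frac{1+\tau_k}{\ell_k}\Bigr).$$
Since $\tau_k\le\ell_k^{1/2}$, we find $\Lambda^{\rm T}y(t)=\hat s$ for almost all $t\le t_0$, and by continuity for all of them. At $t=0$ this gives $\hat s=0$. Hence $y_1\equiv0$.

Suppose that $y_1,\dots,y_j$ vanish identically, with $j<n$. Since $F_j$ does not depend on $y_{j+2},\dots,y_n$, the equation for $\ddot y_j$ gives
$$F_j([y_{j+1}(t)]_{j+1})=0=F_j(0).$$
By H2 and the continuity of $y_{j+1}$, it follows that $y_{j+1}\equiv0$. By induction $y\equiv0$, so that $\dot y(0)=0$ and $F(0)=0$. This contradicts (4.1). ∎

**Lemma 4.2.** *For every $K>0$ there is an $\ell_1$ with the following property. Let $\tau=\tau(x(0))$. If $\ell(x(t))\ge\ell_1$ and $|w(t)|\le K\tau$ on $[0,\tau]$, then $\int_0^\tau|s|^2\,\mathrm dt\ge K\tau$.*

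**Proof.** We use Lemma 4.1 with $2K$ in place of $K$. If $b\le2$, then $\tau_0\le\tau\le2\tau_0$, and the claim is immediate.

If $b>2$, then $\tau=1$. Take $\ell_1$ so large that also $\tau_0\le\frac12$ on $\{\ell\ge\ell_1\}$. Set $t_0=0$ and $t_{i+1}=t_i+\tau_0(x(t_i))$, until $t_i\ge\frac12$. This takes finitely many steps, because the trajectory is bounded on $[0,1]$. The intervals $[t_i,t_{i+1}]$ lie in $[0,1]$, and Lemma 4.1 applies to each of them with the path $w(t_i+\cdot)-w(t_i)$. Summing over $i$ gives the claim. ∎

We now let $w$ be the Wiener process.

**Lemma 4.3.** *Let $\mathcal E$ be admissible and $0<\theta<\beta_{\min}$. There is an $\ell_2$ such that, if $\ell(x)>\ell_2$ and $\tau=\tau(x)$, then*
$$\mathbf E_x\,e^{\theta\mathcal E(x(\tau))}\le e^{-\tau}e^{\theta\mathcal E(x)} .$$

**Proof.** By E2 and Itô's formula,
$$\exp\Bigl(\theta\mathcal E(x(t))+\int_0^t\bigl(c|s|^2-C\bigr)\,\mathrm dt'\Bigr)$$
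is a supermartingale. We fix $K$, take $\ell_1$ from Lemma 4.2, and cover the probability space by three events.

On the first event, the assumptions of Lemma 4.2 hold. It contributes at most $e^{(C-cK)\tau}e^{\theta\mathcal E(x)}$ to the expectation.

On the second, $\sup_{t\le\tau}|w(t)|>K\tau$. Its probability is at most $Ce^{-cK^2\tau}$. We use Hölder's inequality, and E2 for an exponent between $\theta$ and $\beta_{\min}$. The contribution is then at most $Ce^{(C-cK^2)\tau}e^{\theta\mathcal E(x)}$.

The constants so far depend neither on $K$ nor on $x$. Since $\tau\ge1$, we can choose $K$ so that each of these two contributions is at most $\frac13e^{-\tau}e^{\theta\mathcal E(x)}$.

On the third event, the trajectory meets $\{\ell\le\ell_1\}$ during $[0,\tau]$. By the strong Markov property, it contributes at most $e^{C\tau}\sup_{\{\ell\le\ell_1\}}e^{\theta\mathcal E}$. By E1, this is less than $\frac13e^{-\tau}e^{\theta\mathcal E(x)}$ when $\ell(x)$ is large. ∎

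**Proof of Proposition 3.3.** We convert the state-dependent drift of Lemma 4.3 into a drift at time one, in the spirit of [MT]. Let $f=e^{\theta\mathcal E}$ and $\tilde f=e^{\theta'\mathcal E}$. Take $\ell_2$ from Lemma 4.3 for the exponent $\theta'$, and set $\mathcal C=\{\ell\le\ell_2\}$. Let $k_{\mathcal C}$ be the first integer $k\ge0$ with $x(k)\in\mathcal C$, and define
$$\mathcal W(x)=\mathbf E_x\sum_{k=0}^{k_{\mathcal C}}e^{k/2}f(x(k)).$$
Clearly $\mathcal W\ge f$.

For the upper bound, set $t_0=0$ and $t_{i+1}=t_i+\tau(x(t_i))$. Let $N$ be the first $i$ with $x(t_i)\in\mathcal C$. The $t_i$ are integers, $t_i\ge i$, and $k_{\mathcal C}\le t_N$. By Lemma 4.3 and induction,
$$\mathbf E_x\bigl[1_{\{i<N\}}\,e^{t_i}\tilde f(x(t_i))\bigr]\le\tilde f(x).$$
Moreover, since $P^kf\le e^{Ck}f$,
$$\sum_{k=1}^{\tau(x)}e^{k/2}P^kf(x)\le e^{C\tau(x)}f(x)\le C\tilde f(x).$$
The last step follows from E1 if $\theta'>\theta$, and from $\tau=1$ if $b\ge2$. Splitting the sum which defines $\mathcal W$ at the times $t_i$, we get
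$$\mathcal W(x)\le f(x)+C\sum_{i\ge0}\mathbf E_x\bigl[1_{\{i<N\}}e^{t_i/2}\tilde f(x(t_i))\bigr]\le f(x)+C\sum_{i\ge0}e^{-i/2}\tilde f(x)\le C\tilde f(x).$$

Outside $\mathcal C$, the Markov property gives $\mathcal W=f+e^{1/2}P^1\mathcal W$. On $\mathcal C$ we have $P^1\mathcal W\le CP^1\tilde f\le C\tilde f\le C$, by E1. This proves the proposition. ∎

## 5. A Chain without Steady State: Proof of Theorem 2.3

We first construct one well which is cheaper to enter than to leave. We then repeat it on a sequence of growing scales.

### 5.1. Construction of one well

Let $\mathbf e\in\mathbf R^n$ satisfy $\mathbf e_n=1$ and $(\mathbf{Qe})_j=0$ for $j<n$, and put $\omega_0^2=\mathbf e\cdot\mathbf{Qe}$. For a function $v$ on $\mathbf R$ we define
$$V_v(q)=v(q_n)+V_0(q-q_n\mathbf e)=V_0(q)+v(q_n)-\tfrac12\omega_0^2q_n^2 .$$
We write $\bar x(z)=(z\mathbf e,0,0)$. This state has energy $v(z)$, and it is an equilibrium if and only if $v'(z)=0$. There are no other equilibria.

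We call a solution of (2.1) with potential $V_v$ and $w=0$ *free*. Along a free solution, $\dot G=-\sum_\alpha\gamma_\alpha s_\alpha^2$. We will use the following fact.

**(F)** *If the variables $s_\alpha$ of the left bath vanish on $[0,\infty)$ along a free solution, then $q$ is constant and is a critical point of $V_v$.*

Indeed, in that case $p_1\equiv0$. Since $\mathbf Q_{j,j+1}\ne0$, the coordinates $q_2,\dots,q_n$ are, one after the other, constant. Then $s(t)\to0$, and so $\nabla V_v(q)=\Lambda s$ must vanish. By (F) and LaSalle's invariance principle, every bounded free solution converges to the set of equilibria.

Let $S=\omega_0^2$. We take $v$ smooth, with the following properties.

**V1)** $v(z)=\frac12\omega_0^2z^2$ outside $[1,4]$, and $0<v(z)\le\frac12\omega_0^2z^2$ on $[1,4]$.

**V2)** The critical points of $v$ are $0$, $2$ and $3$, and $v(z)=S-(z-2)^2$ near $z=2$.

**V3)** $v(z)=\frac12(S-D)+\frac12\omega^2(z-3)^2$ for $|z-3|\le r$, where $r=\sqrt{2D}/\omega$.

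We fix $v$ on $(-\infty,2]$ now. For any $D\in(0,S)$ and any $\omega$ with $r<\frac12$, it can be extended so that V1–V3 hold, because $v(3\pm r)=\frac12(S+D)<S$. We choose $D$ and $\omega$ below.

A *control* is an absolutely continuous path $h$ with $h(0)=0$, which is used in place of $w$ in (2.1). Its *cost* is $\frac12\int|\dot h|^2\,\mathrm dt$.

**Lemma 5.1.** *There is an $A_0\in(0,\beta_{\rm R}S)$, which depends on $v$ only through its restriction to $(-\infty,2]$, with the following property. For every $\delta>0$, some control of cost at most $A_0$ drives $0$, in a finite time, to within distance $\delta$ of $\bar x(3)$.*

**Proof.** Let $x^\varepsilon(t)$ be the free solution starting at $\bar x(2-\varepsilon)$. Its energy is below $S$, so it stays in $\{q_n<2\}$ and converges to $0$. Let $\mathcal Q_{\rm L}(\varepsilon)$ and $\mathcal Q_{\rm R}(\varepsilon)$ be the integrals over $[0,\infty)$ of $\sum\gamma_\alpha s_\alpha^2$, the sum running over the left and the right bath, respectively. Then $\mathcal Q_{\rm L}+\mathcal Q_{\rm R}\le S$.

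We claim that $c_0=\liminf_{\varepsilon\to0}\mathcal Q_{\rm L}(\varepsilon)$ is positive. Each $x^\varepsilon$ passes through the compact set $\{G\le S,\ q_n=1\}$. If $c_0=0$, a limit of such points starts a free solution along which the left variables vanish. This contradicts (F), since $v'(1)\ne0$. We set
$$A_0=\beta_{\rm R}S-\tfrac12(\beta_{\rm R}-\beta_{\rm L})\,c_0 .$$

Near $0$ and near $\bar x(2)$ the equations are linear, and the bracket computation of Lemma 3.1 is Kalman's rank condition. Hence two points within a small distance $\varepsilon'$ of one of these equilibria can be joined in unit time at a cost $O(\varepsilon'^2)$. The trajectory stays within distance $O(\varepsilon')$ of the equilibrium, and so in the linear region.

We also use time reversal, as in [RT1]. Let $\Theta(q,p,s)=(q,-p,s)$. For $0\le t\le t_1$, the path $\Theta x^\varepsilon(t_1-t)$ solves (2.1) with the control $\Sigma\dot h=2\Gamma s$. The cost of this control is
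$$\sum_\alpha\frac{\gamma_\alpha}{T_\alpha}\int_0^{t_1}s_\alpha^2\,\mathrm dt\le\beta_{\rm L}\mathcal Q_{\rm L}+\beta_{\rm R}\mathcal Q_{\rm R}\le\beta_{\rm R}S-(\beta_{\rm R}-\beta_{\rm L})\mathcal Q_{\rm L}(\varepsilon).$$

We now steer from $0$ to $\Theta x^\varepsilon(t_1)$, follow the reversed path to $\bar x(2-\varepsilon)$, and steer from there to $\bar x(2+\varepsilon)$. If we take $\varepsilon$ small and then $t_1$ large, the total cost is at most $A_0$. From $\bar x(2+\varepsilon)$ we follow the free solution, at no cost. Its energy is below $S$, so it stays in $\{q_n>2\}$ and converges to $\bar x(3)$. ∎

Inside the well, the dynamics is the linear one with potential $V_v$ for $v(z)=\frac12\omega^2z^2$. This linear system is asymptotically stable, by (F). Let $\sigma^2(\omega)$ be the variance of $q_n$ in its steady state. The next lemma says that a stiff well is at the temperature of the nearest bath.

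**Lemma 5.2.** *We have $\omega^2\sigma^2(\omega)\to T_{\rm R}$ as $\omega\to\infty$.*

The proof is given in Appendix C. We now choose $D<S$ with $\beta_{\rm R}D>A_0$. We then choose $\omega$ so large that $r<\frac12$ and
$$\frac{r^2}{2\sigma^2(\omega)}=\frac D{\omega^2\sigma^2(\omega)}>A_0 .\tag{5.1}$$
We extend $v$ accordingly.

### 5.2. Infinitely many wells

Let $u_*(z)=v(z)-\frac12\omega_0^2z^2$, which is supported in $[1,4]$. With $R_k=(k+4)!$, we define
$$u(z)=\sum_{k\ge1}R_k^2\,u_*(z/R_k),\qquad V(q)=V_0(q)+u(q_n).$$
The terms of the sum have disjoint supports. Hence $u$ is smooth, and its derivatives of order at least two are bounded. By V1 we have $v(z)\ge\frac c2\omega_0^2z^2$ for some $c\in(0,1)$, and therefore $cV_0\le V\le V_0$.

Let $I_k=[(3-r)R_k,(3+r)R_k]$. We estimate the time spent in the $k$-th well, and then the probability of entering it.

**Staying in the well.** As long as $q_n\in I_k$, the difference $x(t)-R_k\bar x(3)$ solves the linear equation of Lemma 5.2. Suppose that its initial norm is at most $2\delta R_k$. The $q_n$-component of the linear solution is the sum of two terms. The first is deterministic and bounded by $C_1\delta R_k$, with $C_1$ independent of $\delta$ and $k$. The second is a centered Gaussian process $\xi(t)$ with variance at most $\sigma^2=\sigma^2(\omega)$.

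The variance of $\dot\xi$ is also bounded, so $\mathbf E\sup_{[j,j+1]}|\xi|\le C_2$ uniformly in $j$. Borell's inequality [AT, Theorem 2.1.1] gives
$$\mathbf P\Bigl(\sup_{[j,j+1]}|\xi|\ge y\Bigr)\le2\exp\Bigl(-\frac{(y-C_2)^2}{2\sigma^2}\Bigr)\qquad(y>C_2).$$
By (5.1), we can fix $\delta<r/C_1$ and $A_1$ such that
$$A_0<A_1<\frac{(r-C_1\delta)^2}{2\sigma^2}.$$
Let $h$ be the control of Lemma 5.1 for this $\delta$, and let $t_*$ be its duration. Put $N_k=\lceil e^{A_1R_k^2}\rceil$. Summing the Gaussian bound over unit intervals, we find, for large $k$,
$$\mathbf P_x\bigl(q_n(t)\in I_k\text{ for all }t\le N_kt_*\bigr)\ge\tfrac12\qquad\text{if }|x-R_k\bar x(3)|\le2\delta R_k .\tag{5.2}$$

**Entering the well.** Let $\mathcal K$ be compact. The process $x(t)/R_k$ solves (2.1) with the noise $w/R_k$ and with $u$ replaced by $u_k(z)=R_k^{-2}u(R_kz)$. The functions $u_k'$ are uniformly Lipschitz. They converge locally uniformly to $u_*'$, because $R_{k+1}/R_k\to\infty$.

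By Gronwall's inequality, there is an $\varepsilon>0$ such that the following holds for large $k$. If $x(0)\in\mathcal K$ and $|w-R_kh|\le\varepsilon R_k$ on $[0,t_*]$, then $|x(t_*)-R_k\bar x(3)|\le2\delta R_k$. By the Cameron–Martin formula and the symmetry $w\to-w$, this condition on $w$ has probability at least
$$e^{-A_0R_k^2}\;\mathbf P\Bigl(\sup_{t\le t_*}|w|\le\varepsilon R_k\Bigr).$$
Therefore, for large $k$,
$$\mathbf P_x\bigl(|x(t_*)-R_k\bar x(3)|\le2\delta R_k\bigr)\ge\tfrac12e^{-A_0R_k^2}\qquad\text{if }x\in\mathcal K.\tag{5.3}$$

**End of the proof.** Suppose that $\mu$ is an invariant probability measure, and choose a compact set $\mathcal K$ with $\mu(\mathcal K)>0$. For the stationary process, consider the events
$$E_j=\bigl\{x(jt_*)\in\mathcal K,\ \text{ and }q_n(t)\in I_k\text{ for }(j+1)t_*\le t\le N_kt_*\bigr\},\qquad j=0,\dots,N_k-1 .$$
For large $k$, the set $\mathcal K$ does not meet $\{q_n\in I_k\}$, so these events are disjoint. By (5.2), (5.3) and the Markov property, each has probability at least $\frac14\mu(\mathcal K)e^{-A_0R_k^2}$. Hence
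$$1\ge\tfrac14\,\mu(\mathcal K)\,e^{(A_1-A_0)R_k^2},$$
which is false for large $k$. The proof of Theorem 2.3 is complete. ∎

## Appendix A: Verification of the Examples

**Example 1.** With $b=2$, the maps $F^k$ are uniformly Lipschitz and $|F^k(0)|\le1$. So a subsequence converges uniformly on the unit ball. The definiteness assumption gives
$$\bigl|z\cdot\bigl(F_j^k([z]_{j+1})-F^k_j(0)\bigr)\bigr|\ge c|z|^2,$$
and this passes to the limit. Condition H3 holds already with $|\nu|=1$.

**Example 2.** By Euler's relation, $z\cdot\nabla U_j(z)\ge c|z|^a-C$ and $z\cdot\nabla W_j(z)\ge c|z|^b-C$. Hence $q\cdot\nabla V\ge c|q|^a-C$, so that $|\nabla V|\ge c|q|^{a-1}-C$. This proves H1.

Let $|\nabla V(q^k)|\le\ell_k^{b-1}$, and put $m_k=|q^k|+\ell_k$. Since $a\le b$, we have $m_k^{a-1}\le C\ell_k^{b-1}$. Uniformly for $|y|\le1$,
$$\ell_k^{1-b}\nabla U_j(q_j^k+\ell_ky_j)=\frac{m_k^{a-1}}{\ell_k^{b-1}}\Bigl(\nabla U_j^\infty\Bigl(\frac{q_j^k+\ell_ky_j}{m_k}\Bigr)+o(1)\Bigr).$$
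These terms are bounded, and they converge uniformly along a subsequence. Next, the identity
$$\nabla W_j(q_{j+1}-q_j)=\sum_{i\le j}\bigl(\nabla U_i(q_i)-\nabla_{q_i}V(q)\bigr)\tag{A.1}$$
shows that $|q_{j+1}^k-q_j^k|\le C\ell_k$. We may thus assume that $(q_{j+1}^k-q_j^k)/\ell_k\to z_j$. The rescaled force of the $j$-th spring then converges uniformly to $\nabla W_j^\infty(z_j+y_{j+1}-y_j)$. Finally,
$$F_j([z]_{j+1})-F_j(0)=\nabla W_j^\infty(z_j)-\nabla W_j^\infty(z_j+z),$$
and H2 follows from local injectivity.

If instead the $\nabla U_j$ are bounded, as in Theorem 2.2, the rescaled pinning forces tend to zero. The argument from (A.1) on is unchanged, and H2 again holds.

## Appendix B: Proof of Lemma 3.2

For the first part we use an idea of Hairer [Ha1]. We have $P^t(x,O)>0$ if and only if some continuous path $w$ drives $x$ into $O$ at time $t$. Since $\Sigma$ is invertible, this property does not depend on the temperatures. We may therefore take both equal to $1/\beta$. The Gibbs measure $\pi=Z^{-1}e^{-\beta G}\mathrm dx$ is then invariant.

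Let $A=\{x:P^t(x,O)=0\text{ for all }t>0\}$. By Lemma 3.1, $A$ is closed, and it suffices to take rational $t$ in its definition. The Chapman–Kolmogorov equation then gives $P^1(x,A)=1$ for $x\in A$, that is, $P^11_A\ge1_A$. By invariance, equality holds $\pi$-almost everywhere.

So the continuous function $P^11_A$ takes only the values 0 and 1, and it is constant because $X$ is connected. If $A$ is not empty, the constant is 1. Then $\pi(A)=1$, which implies $\pi(O)=0$. This is impossible.

For the second part, choose open balls $O$ and $B$ such that the density of $P^1$ is bounded below by a positive constant on $O\times B$. By the first part and continuity, there are a ball $B'\subset B$ and an open interval $J$ such that $P^t(y,O)>0$ for $y\in B'$ and $t\in J$. Thus $P^t(x,O)>0$ for $x\in O$ and $t\in1+J$. By iteration this holds for $t\in k(1+J)$, $k\ge1$, and hence for all large $t$.

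By the first part again, every point has a neighborhood on which $P^t(\cdot,O)>0$ for some fixed $t$. Covering $\mathcal K$ by finitely many of them, we see that $P^{t-1}(\cdot,O)>0$ on $\mathcal K$ for all large $t$. This function is continuous, so it has a positive minimum on $\mathcal K$. One more step of length one gives the claim. ∎

## Appendix C: Proof of Lemma 5.2

We take Fourier transforms in time and eliminate $s$. The stationary solution satisfies $Z(k)\hat q=(\hat f_{\rm L},0,\dots,0,\hat f_{\rm R})$, with
$$Z(k)=\mathbf Q-k^2+\zeta_{\rm L}(k)\Pi_1+\bigl(\zeta_{\rm R}(k)+\omega^2-\omega_0^2\bigr)\Pi_n,\qquad\zeta_i(k)=\sum_m\frac{\mathrm ik\,\lambda_{i,m}^2}{\gamma_{i,m}+\mathrm ik}.$$
Here $\Pi_j$ projects on the $j$-th coordinate. The random forces $f_{\rm L}$ and $f_{\rm R}$ are independent, with spectral densities $T_iJ_i(k)$, where
$$J_i(k)=\sum_m\frac{2\lambda_{i,m}^2\gamma_{i,m}}{\gamma_{i,m}^2+k^2}.$$
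Therefore $\sigma^2=T_{\rm L}\sigma_{\rm L}^2+T_{\rm R}\sigma_{\rm R}^2$, with
$$\sigma_{\rm L}^2=\int\frac{\mathrm dk}{2\pi}\,|(Z^{-1})_{n1}|^2J_{\rm L},\qquad\sigma_{\rm R}^2=\int\frac{\mathrm dk}{2\pi}\,|(Z^{-1})_{nn}|^2J_{\rm R}.$$
For $T_{\rm L}=T_{\rm R}=1$ the steady state is the Gibbs state, so $\sigma_{\rm L}^2+\sigma_{\rm R}^2=\omega^{-2}$. It remains to show that $\omega^2\sigma_{\rm L}^2\to0$.

Let $Z'(k)$ be the matrix $Z(k)$ with the last row and column removed. It does not depend on $\omega$, and it is invertible for all real $k$. Indeed, $Z'(0)$ is positive definite. If $k\ne0$ and $Z'y=0$, then $0={\rm Im}(\bar y\cdot Z'y)=|y_1|^2\,{\rm Im}\,\zeta_{\rm L}(k)$. Hence $y_1=0$, and the tridiagonal form gives $y=0$.

By Schur's formula,
$$(Z^{-1})_{nn}=\frac1{\omega^2+\phi(k)},\qquad(Z^{-1})_{n1}=g(k)\,(Z^{-1})_{nn},\qquad g=-\mathbf Q_{n,n-1}\,(Z'^{-1})_{n-1,1}.$$
The functions $\phi$ and $g$ are continuous and independent of $\omega$, and $g(k)\to0$ as $|k|\to\infty$. Since $J_{\rm L}/J_{\rm R}$ is bounded and $\omega^2\sigma_{\rm R}^2\le1$, we have for every $N$
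$$\omega^2\sigma_{\rm L}^2\le\int_{|k|\le N}\frac{\mathrm dk}{2\pi}\,\frac{\omega^2|g|^2J_{\rm L}}{|\omega^2+\phi|^2}+C\sup_{|k|>N}|g(k)|^2 .$$
We let $\omega\to\infty$ and then $N\to\infty$. ∎
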